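\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{Prop}{Proposition}[subsection]
\newtheorem{Theo}[Prop]{Theorem}
\newtheorem{Conj}[Prop]{Conjecture}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Def}[Prop]{Definition}
\numberwithin{equation}{subsection}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}
\newcommand{\Ocal}{\mathcal O}\newcommand{\Lcal}{\mathcal L}\newcommand{\Hcal}{\mathcal H}
\newcommand{\Ccal}{\mathcal C}\newcommand{\Kcal}{\mathcal K}\newcommand{\Xcal}{\mathcal X}
\newcommand{\Acal}{\mathcal A}\newcommand{\Bcal}{\mathcal B}\newcommand{\Rcal}{\mathcal R}
\newcommand{\Ycal}{\mathcal Y}\newcommand{\Ncal}{\mathcal N}
\newcommand{\Hecke}{\mathbf T}\newcommand{\z}{\mathbf z}\newcommand{\dd}{\mathbf d}
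\newcommand{\Mb}{\mathbf M}\newcommand{\xb}{\mathbf x}
\newcommand{\mgot}{\mathfrak m}\newcommand{\egot}{\mathfrak e}
\newcommand{\rhobar}{\bar\rho}\newcommand{\eps}{\varepsilon}
\newcommand{\Gp}{G_{\Q_p}}\newcommand{\RGamma}{\mathrm R\Gamma}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Det}{Det}\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Iw}{Iw}\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Nrd}{Nrd}

\title{The Equivariant Tamagawa Number Conjecture over Hecke algebras for modular motives of large residual image}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\renewcommand{\abstractname}{Résumé}
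\begin{abstract}
Soit $p\geq5$. Nous établissons la Conjecture Équivariante sur les Nombres de Tamagawa sur l'algèbre de Hecke $p$-adique de toute représentation résiduelle modulaire de grande image dont la semi-simplifiée en $p$ n'est pas scalaire. La conjecture principale de Kato en résulte pour toutes les formes primitives correspondantes.
\end{abstract}
\renewcommand{\abstractname}{Abstract}
\begin{abstract}
Let $p\geq5$. We establish the Equivariant Tamagawa Number Conjecture over the $p$-adic Hecke algebra of every modular residual representation of large image whose semisimplification at $p$ is not scalar. Kato's main conjecture follows for all the corresponding newforms of weight at least $2$, whatever their level, character and reduction at $p$. The proof combines Yoshida lifts at an Eisenstein prime with tamely ramified twists.
\end{abstract}
{\footnotesize\tableofcontents}

\section{Introduction}
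\subsection{Equivariant conjectures and congruent modular forms}
Eigencuspforms which are congruent modulo a prime $p$ are the classical points of a local $p$-adic Hecke algebra. This article shows that, when their common residual representation is large, the special values of their $L$-functions come from a single basis of a determinant of Galois cohomology over that algebra.

Let $\rhobar:G_\Q\to\GL_2(\bar\F_p)$ be odd and irreducible, hence modular \cite{KW}. Let $\Sigma$ be a finite set of primes containing $p$ and the primes at which $\rhobar$ ramifies. Write $\Hecke_\Sigma$ for the corresponding local $p$-adic Hecke algebra, $T_\Sigma$ for its Galois representation, and $\Hecke_{\Sigma,\Iw}$, $T_{\Sigma,\Iw}$ for their cyclotomic deformations. The Equivariant Tamagawa Number Conjecture (ETNC) of Kato \cite{Ka93} predicts that the zeta elements of \cite{Ka04} are the specializations of a basis of the fundamental line
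\[
\Delta(T_{\Sigma,\Iw})=\Det^{-1}\RGamma(G_{\Q,\Sigma},T_{\Sigma,\Iw})\otimes\Det^{-1}T_{\Sigma,\Iw}(-1)^+ .
\]

\begin{Theo}\label{TheoIntro}
Let $p\geq5$. Assume that $\rhobar$ satisfies the following hypotheses.
\begin{enumerate}
\item\label{HypImage} The order of its image is divisible by $p$ and, if $p=5$, its projective image is not $A_5$.
\item\label{HypLocal} The semisimplification of $\rhobar|_{\Gp}$ is not scalar.
\end{enumerate}
Then the ETNC with coefficients in $\Hecke_{\Sigma,\Iw}$ holds for every $\Sigma$: the module $\Delta(T_{\Sigma,\Iw})$ has a unique basis $\z_{\Sigma,\Iw}$ which specializes to the $\Sigma$-imprimitive zeta element of Kato at every classical point. In particular, the main conjecture \cite[Conjecture 12.10]{Ka04} holds for every newform of weight at least $2$ whose residual representation is a twist of $\rhobar$.
\end{Theo}

The ETNC over Hecke algebras was put forward by Fouquet \cite{Fo16}. Besides conditions on the image and hypothesis \ref{HypLocal}, his main theorem needs a classical point at which the main conjecture is already known. Such a point is either assumed to exist, or obtained from a prime exactly dividing the conductor of $\rhobar$ together with conditions at $p$ and on $\det\rhobar$. Theorem \ref{TheoIntro} removes this requirement. Universal zeta morphisms have since been constructed by Nakamura \cite{Nak} and Colmez--Wang \cite{CW}, and we formulate the conjecture in their terms, as in \cite{FW,Fo25}.

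The previous lower bounds for Selmer groups in this setting come from Eisenstein congruences on unitary groups, and concern forms of trivial character. In the ordinary case, the ramification hypothesis of Skinner--Urban \cite{SU} was removed by Burungale--Castella--Skinner \cite{BCS} and Xu \cite{Xu}. In the non-ordinary case, Burungale--Skinner--Tian--Wan \cite{BSTW} treat semistable elliptic curves. Castella--Liu--Wan \cite{CLW} treat the central branch in weight $k<p$ and squarefree level, under a root number condition if $k>2$. Fouquet--Wan \cite{FW} allow any reduction at $p$. They need a prime at which $\rhobar$ is a ramified Steinberg representation of prescribed sign, and they exclude the twists of $1\oplus\bar\chi_{\cyc}$ at $p$. Finally, \cite{Fo25} propagates known cases through the Hecke algebra under restrictions on $\rhobar|_{\Gp}$ and on the tame level. None of these results is used below. The gain is largest when $\rhobar|_{\Gp}$ is irreducible.

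One expects the ETNC to hold for every $\rhobar$. We do not reach $p=3$, nor the representations excluded by hypotheses \ref{HypImage} and \ref{HypLocal}; see the concluding remarks.

\subsection{Outline of the proof}
\subsubsection{Yoshida lifts at an Eisenstein prime}
Congruences between Yoshida lifts and stable Siegel forms were used in \cite{AK,BDS} to construct elements in the Selmer group of a product $f\times g$; see also \cite{HN1,HN2,HP}. We take for $g$ an \emph{Eisenstein} eigenvector, modulo a high power of $p$, on a definite quaternion algebra. The Rankin--Selberg value then splits into two critical values of $f$. The resulting congruences are of the kind conjectured by Harder \cite{Har}, and a similar device is used for numerical instances of that conjecture in \cite{DPRT}.

We obtain that a product of two twisted $L$-values of $f$ divides the product of the orders of the two Selmer groups, times an auxiliary factor. This factor consists of two other twisted values of $f$ and of a Dirichlet $L$-value, and it depends on a free character $\chi$.

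\subsubsection{Tame twists}
To remove the auxiliary factor, we twist by characters of $p$-power order and of conductor prime to $p$, and we patch these twists into a power series ring. Such horizontal families go back to Mazur--Tate and are studied in \cite{KN}. We show that Selmer complexes can be made as non-degenerate as possible over this ring.

The divisibility above then says that if the $L$-function does not vanish modulo $p$ on the families through two characters $\alpha$ and $\beta$, it does not vanish on the family through $\sqrt{\alpha\beta}$. Starting from the characters provided by Ash--Stevens \cite{AS} and taking square roots repeatedly, we reach every character. The auxiliary factor then disappears.

\subsubsection{Organization of the article}
Section 2 gathers facts on modular forms and states the conjecture. Section 3 studies tame twists and shows that the zeta element lies in the fundamental line. Section 4 proves the divisibility coming from Yoshida lifts. Section 5 proves the main results.

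\subsubsection*{Notations}
We fix $p\geq5$, an isomorphism $\C\simeq\bar\Q_p$ and the valuation $v_p$. The ring $\Ocal$ is the ring of integers of a finite extension of $\Q_p$, enlarged when necessary, with uniformizer $\varpi$ and residue field $\F$. The sign $\doteq$ denotes equality up to a unit. We put $\Sigma^{(p)}=\Sigma\setminus\{p\}$.

The element $\Fr(\ell)$ is the arithmetic Frobenius, and $\chi_{\cyc}$ has Hodge--Tate weight $1$. A Dirichlet character $\eta$ is identified with the Galois character sending $\Fr(\ell)$ to $\eta(\ell)$. For a newform $f$, the $\Ocal$-lattice $\rho_f$ satisfies $\tr\rho_f(\Fr(\ell))=a_\ell(f)$. The group $\Gamma$ is the Galois group of the $\Z_p$-extension of $\Q$, and the subscript $\Iw$ denotes $-\hat\otimes\Z_p[[\Gamma]]$.

From now on, $\rhobar$ satisfies the hypotheses of theorem \ref{TheoIntro}. These are invariant under twists.

\section{The ETNC for modular motives}
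\subsection{Modular curves, modular symbols}
\subsubsection{Galois representations and cohomology}
\begin{Def}
A newform $f$ of weight $k\geq4$, level $N$ and character $\eps$ is \emph{convenient} if $p\nmid N$, if $\rhobar_f$ is a twist of $\rhobar$, and if either $a_p(f)$ is a unit (the ordinary case) or $a_p(f)$ is not a unit and $k\leq p+1$ (the supersingular case).
\end{Def}
In the supersingular case, $\rhobar_f|_{\Gp}$ is irreducible \cite{Edi}. In the rest of this subsection, $f$ is convenient.

\begin{Lem}\label{LemImage}
The image of $\rhobar$ contains a conjugate of $\SL_2(\F_p)$. The group $\rho_f(G_{\Q^{\mathrm{ab}}})$ contains $-\upsilon$ for a unipotent $\upsilon$ which is non-trivial modulo $\varpi$.
\end{Lem}
\begin{proof}
By Dickson's classification, the derived group of the image of $\rhobar$ is conjugate to some $\SL_2(\F_{p^a})$. If $p^a\geq7$, then $\rho_f(G_{\Q^{\mathrm{ab}}})$ contains a conjugate of $\SL_2(\Z_p)$ by \cite{Man}.

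Otherwise the projective image is $\mathrm{PGL}_2(\F_5)$. Lift a generator of its diagonal torus to an element $d$ of order $4$ in the projective image of $\rho_f$. It normalizes the pro-$5$ group lying above the upper unipotent matrices. By \cite{HR}, this group contains an element $\upsilon$, non-trivial modulo $\varpi$, such that $d\upsilon d^{-1}=\upsilon^i$ with $i^2=-1$. The ratio $\mu$ of the eigenvalues of $\upsilon$ satisfies $\mu^i=\mu^{\pm1}$, so $\mu=1$. Moreover $\upsilon$ is a power of a commutator. Finally, $-1$ lies in the derived group because the kernel of reduction is pro-$p$.
\end{proof}

Let $W_n$ be the module of homogeneous polynomials of degree $n$ in $X=(X_1,X_2)$ over $\Ocal$. For a finite $\Ocal$-algebra $R$, let $\Hcal(R)$ be the direct limit of the groups $H^1(Y(U),R)$ over all modular curves. After a non-Eisenstein localization, classes of level prime to $p$ with coefficients in $W_n^\vee\otimes R$ are the same as $\GL_2(\Z_p)$-maps $W_n\to\Hcal(R)$.

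\begin{Lem}\label{LemMonomial}
Let $\phi$ be a non-zero $\GL_2(\Z_p)$-map from $W_{k-2}$ to a smooth $\F$-representation of $\GL_2(\Q_p)$ such that $T_p\phi=a_p(f)\phi$. Then $\phi$ vanishes on no monomial.
\end{Lem}
\begin{proof}
If $k\leq p+1$, then $W_{k-2}/\varpi$ is irreducible. Otherwise $a_p(f)$ is a unit. Modulo $p$ we have
\[
(T_p\phi)(w)=\sum_{Y\in\mathbb P^1(\F_p)}w(Y)\,g_Y\phi(X_1^{k-2})
\]
for suitable $g_Y\in\GL_2(\Q_p)$. So $\phi(X_1^{k-2})\neq0$, and $\phi$ factors through the principal series of homogeneous functions on $\F_p^2\setminus\{0\}$. A submodule of this principal series which contains a non-constant function contains $X_1^{k-2}$.
\end{proof}

\begin{Lem}\label{LemMultOne}
Let $C\geq5$ be prime to $p$. Let $\mgot$ be a maximal ideal of the full Hecke algebra of weight $k$ and level $\Gamma_1(C)$ which is attached to $\rhobar_f$ and contains $T_p-a_p(f)$. Then $H^1(Y_1(C),W_{k-2}^\vee\otimes\F)[\mgot]$ has dimension $2$.
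\end{Lem}
\begin{proof}
In the ordinary case, this is \cite[Theorem 2.1]{Wil} together with Hida's control theorem, by hypothesis \ref{HypLocal}; see \cite[\S3.1]{EPW}. In the supersingular case with $k<p$, it is \cite[Theorem 2.1]{FJ}. The supersingular representations of $\GL_2(\Q_p)$ of weights $k$ and $p+3-k$ are isomorphic up to twist \cite{Br}. By Frobenius reciprocity in $\Hcal(\F)$, the kernels of $T_p$ in these two weights are therefore isomorphic up to twist. This reduces the weights $p$ and $p+1$ to the weights $3$ and $2$.
\end{proof}

\subsubsection{Special values}
Let $\Omega^\pm$ be periods for which the two classes $w\mapsto\int f(z)w(z,1)dz/\Omega^\pm$ are integral and non-zero modulo $\varpi$. Suppose that $\Sigma$ contains the primes dividing $Np$. For $1\leq s\leq k-1$ and a Dirichlet character $\eta$ unramified outside $\Sigma^{(p)}$, put
\[
\Lcal_s(\eta)=\frac{\Gamma(s)\,L^{\Sigma^{(p)}}(f,\eta,s)}{(2\pi i)^s\,\Omega^\pm},
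\]
with the critical sign. The Euler factors at $\Sigma^{(p)}$ are removed and the one at $p$ is kept.

Expanding $\eta$ in additive characters shows that these numbers are the values of an element of a group ring over $\bar\Z_p$, which is a variant of the Mazur--Tate element. Thus $\Lcal_s(\eta)$ also makes sense for $\eta$ with values in $(\Ocal/\varpi^h)^\times$. By Ihara's lemma, the classes of $f$ remain non-zero modulo $\varpi$ when Euler factors at primes other than $p$ are removed. The same then holds after a twist by $\eta$, because twisting by $\eta^{-1}$ undoes it.

The next lemma is a form of the non-vanishing theorem of Ash--Stevens \cite{AS}.

\begin{Lem}\label{LemSeed}
Let $\psi$ be a Dirichlet character of conductor prime to $p$, let $1\leq s\leq k-1$ and let $C\geq1$. There is a character $\chi$ of conductor prime to $p$ and of order prime to $2C$ such that $\Lcal_s(\psi\chi)$ is a unit for a suitable $\Sigma$.
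\end{Lem}
\begin{proof}
Let $\phi$ be the normalized modular symbol of $\sum\psi(n)a_n(f)e^{2\pi inz}$, with the sign for which $r\mapsto\phi\{r,\infty\}(z^{s-1})$ is even. We may assume that $C$ is divisible by $4p$ and by the level of $\phi$. Put $\phi_s=\phi(z^{s-1})\bmod\varpi$. By lemma \ref{LemMonomial}, $\gamma\mapsto\phi_s\{0,\gamma0\}$ is a non-zero homomorphism on $\Gamma(C)$. It is trivial on the stabilizer of $0$ and is not constant on its complement. So there is a $\gamma$ with $\gamma0\neq0$ and $\phi_s\{\gamma0,\infty\}\neq0$.

Multiply $\gamma$ on the left by a lower unipotent matrix. By Dirichlet's theorem, we can arrange that $\gamma0=b/\ell$, where $C\mid b$ and $\ell\equiv-1\bmod C$ is prime. The even function $a\mapsto\phi\{a/\ell,\infty\}((z-a/\ell)^{s-1})$ on $(\Z/\ell)^\times$ is then non-zero modulo $\varpi$. As $(\ell-1)/2$ is prime to $C$, its Fourier coefficient at some even character is a unit. This coefficient is a multiple of $\Lcal_s(\psi\chi)$ for an even $\chi$ of conductor dividing $\ell$.
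\end{proof}

\subsection{Statement of the conjecture and review of known results}
The ring $\Hecke_\Sigma$ is the local factor at $\rhobar$ of the Hecke algebra of completed cohomology, of sufficiently small tame level at $\Sigma$. It is reduced and flat over $\Ocal$. A point $x$ is classical if $T_x$ is a Tate twist of some $\rho_f$ of weight at least $2$. The classical points of weight at least $3$ are Zariski-dense.

Let $T$ be a deformation of $\rhobar$ to a ring $A$. Then $\RGamma(G_{\Q,\Sigma},T)$ is represented by a complex $A^{r+1}\xrightarrow{\Mb}A^r$ in degrees $1$ and $2$. We always choose a basis of $T(-1)^+$. The canonical map $\Delta(T)\to H^1(G_{\Q,\Sigma},T)$ then sends a basis to the vector $\wedge\Mb$ of signed maximal minors of $\Mb$.

\begin{Theo}[{\cite[Theorems 12.4, 12.5]{Ka04}}]\label{TheoKato}
Let $x$ be classical. Then $H^2(G_{\Q,\Sigma},T_{x,\Iw})$ is torsion. There is a zeta element $\z_\Sigma(x)=\dd(x)\cdot\wedge\Mb$, with $\dd(x)\in\operatorname{Frac}\Ocal[[\Gamma]]$, whose localization at $p$ is not torsion. At a critical twist $\rho_f(1-s)\otimes\eta$, its dual exponential is the class of the newform times $L^\Sigma(f,\eta,s)$ divided by the period of the chosen basis. If the weight is at least $3$, then $\dd(x)\in\Ocal[[\Gamma]][1/p]$.
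\end{Theo}

Here $\z_\Sigma(x)$ is Kato's element multiplied by the Euler factors at $\Sigma^{(p)}$. These factors generate the characteristic ideals of the local $H^2$. So $\dd(x)$ is independent of $\Sigma$ up to a unit, and the main conjecture on the branch of $x$ says that $\dd(x)$ is a unit.

\begin{Conj}[ETNC]\label{ConjETNC}
The module $\Delta(T_{\Sigma,\Iw})$ has a basis which specializes to $\z_\Sigma(x)$ at every classical point $x$.
\end{Conj}

Let $\Pi_p(T)$ be the unit ball of the Banach representation of $\GL_2(\Q_p)$ attached to $T|_{\Gp}$, and let $\mathbf D(T)$ be the $(\varphi,\Gamma)$-module of $T$. We normalize twists so that Colmez's functor gives a map
\begin{equation}\label{EqColmez}
\Pi_p(T)^*\longrightarrow\varprojlim\nolimits_\psi\mathbf D(T)^\sharp .
\end{equation}
It sends $\diag(p,1)$-invariant vectors to $\mathbf D(T)^{\psi=1}$, the local Iwasawa cohomology of $T$. If $T$ is an $\Ocal$-lattice, the corresponding map modulo $\varpi$ has finite-dimensional kernel and cokernel \cite{Col}.

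\begin{Theo}[Colmez--Wang \cite{CW}]\label{TheoCW}
The integral completed cohomology localized at $\rhobar$ is the tensor product of $T_\Sigma$, of $\Pi_p(T_\Sigma)$ and of smooth representations at the other primes. Let $v_\Sigma$ be the vector whose Kirillov function is $\mathbf 1_{\Z_v^\times}$ at $v\in\Sigma^{(p)}$ and which is the normalized spherical vector outside $\Sigma$. Evaluate the modular symbol $(0,\infty)$ on $v_\Sigma$ and on the chosen basis. This gives a $\diag(p,1)$-invariant element $\mu_\Sigma\in\Pi_p(T_\Sigma)^*$. Its image $\z_{\Sigma,p}\in H^1(\Gp,T_{\Sigma,\Iw})$ specializes to the localization of $\z_\Sigma(x)$ at every classical point $x$.
\end{Theo}

The integral form of the factorization holds as soon as $\rhobar|_{\Gp}$ is not scalar. The vector $v_\Sigma$ replaces the new vector and accounts for the missing Euler factors.

\section{Tame twists and the universal zeta element}
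\subsection{Twisting data}\label{SubData}
Fix an integer $F$ which is divisible by $4$ and prime to $p$. A \emph{test representation} is a representation $\bar T$ of $G_{\Q,\Sigma}$ of the form $\rhobar(i)\otimes\psi$ or $\F(i)\otimes\chi$. Here $\psi$ and $\chi$ are characters modulo $F$, and the component of $\chi$ at $2$ is odd.

A prime $\ell\notin\Sigma$ is \emph{auxiliary of level $n$} if the following conditions hold.
\begin{enumerate}
\item It is congruent to $1$ modulo $p^n$ and modulo the odd part of $F$.
\item It is congruent to $-1$ modulo the $2$-part of $F$.
\item Neither $1$ nor $-1$ is an eigenvalue of $\rhobar(\Fr(\ell))$.
\end{enumerate}
The trace takes at least $p$ values on a coset of $\SL_2(\F_p)$, and this group is perfect. So such primes exist, with any prescribed Frobenius in the Kummer extension $L_n=\Q(\mu_{p^n},v^{1/p^n}:v\in\Sigma)$ of $\Q(\mu_{p^n})$. At an auxiliary prime, every deformation of a test representation has trivial local cohomology and invertible Euler factor. Adding such primes to $\Sigma$ does not change global cohomology.

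A \emph{twisting datum} consists, for each $n$, of surjections $\vartheta_{0,n},\dots,\vartheta_{d,n}:G_\Q\to\Z/p^n$ whose conductors form a set $Q_n$ of $d+1$ auxiliary primes of level $n$, such that
\[
\vartheta_{0,n}(\Fr(v))=1,\qquad\vartheta_{i,n}(\Fr(v))=0\qquad(v\in\Sigma,\ i\geq1).
\]
The integer $d$ does not depend on $n$. In a \emph{cyclotomic} twisting datum, $\vartheta_{0,n}$ is instead the reduction of a fixed isomorphism $\Gamma\simeq\Z_p$.

Put $\Lambda=\Ocal[[t_0,\dots,t_d]]$, $t=t_0$ and $\bar\Lambda=\Lambda/\varpi$. The group $G_{\Q,\Sigma\cup Q_n}$ acts on the group ring $\Lambda_n=\Lambda/((1+t_i)^{p^n}-1)$ through $\prod(1+t_i)^{\vartheta_{i,n}}$. At $v\in\Sigma$, this action comes from a fixed action on $\Ocal[[t]]$.

Fix a non-principal ultrafilter. As $\Lambda$ is compact, a sequence of elements or matrices over the rings $\Lambda_n$ has a limit over $\Lambda$, which we call its \emph{patching}. The complexes $\RGamma(G_{\Q,\Sigma\cup Q_n},T\otimes\Lambda_n)$ have minimal representatives of constant size, so they can be patched.

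A \emph{torsion point} of $\Lambda$ is a point $\kappa$ at which every $1+t_i$ is a root of unity. It defines a Dirichlet character for each large $n$.

\begin{Lem}\label{LemSmall}
Given finitely many elements of $\Lambda$ which are non-zero modulo $\varpi$, there are torsion points at which all of them have arbitrarily small valuation.
\end{Lem}
\begin{proof}
Their product remains non-zero modulo $\varpi$ after the substitution $1+t_i=(1+t)^{p^{a_i}}$ with $a_0\ll\dots\ll a_d$. Now take $1+t$ of large order.
\end{proof}

\subsection{Selmer complexes}
Let $\bar T$ be a test representation. For $v\in\Sigma$, the complex $\RGamma(G_{\Q_v},\bar T\otimes\F[[t]])$ has trivial $H^0$ and torsion $H^2$. Its $H^1$ is torsion if $v\neq p$, and has rank $\dim\bar T$ if $v=p$.

Let $\mathcal F_p$ be a saturated submodule of this last module, of rank $\dim\bar T^++\delta$. For $v\in\Sigma^{(p)}$, let $\mathcal F_v$ be the whole $H^1$. The local conditions $\mathcal F_v[-1]$ define by derived base change Selmer complexes over the rings $\Lambda_n/\varpi$, which we patch. After inverting $t$, the result is the fibre of the map from global cohomology to the quotient of the local $H^1$ at $p$ by $\mathcal F_p$.

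\begin{Prop}\label{PropGeneric}
The patched Selmer complex has the form $\bar\Lambda^{r+\delta}\to\bar\Lambda^r$. Every twisting datum, cyclotomic or not, can be enlarged so that this matrix has maximal rank outside a closed subset of codimension at least $|\delta|+1$. This can be done for finitely many pairs $(\bar T,\mathcal F_p)$ at once.
\end{Prop}
\begin{proof}
Since the $\mathcal F_v$ are saturated, the residual local conditions are bijective on $H^0$ and injective on $H^1$. So the residual Selmer complex has cohomology $H$ in degree $1$ and $H'^\vee$ in degree $2$, where $H\subset H^1(G_{\Q,\Sigma},\bar T)$ and $H'\subset H^1(G_{\Q,\Sigma},\bar T^*(1))$ are dual Selmer groups. The first assertion follows from the Euler characteristic formula.

Let $\ell$ be an auxiliary prime of level $n$ which splits in $L_n$, and let $\vartheta_\ell$ be a character of conductor $\ell$ onto $\Z/p^n$. It is trivial at all $v\in\Sigma$. The coefficient of the corresponding variable in the matrix is the Poitou--Tate pairing
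\[
h_\ell(c,c')=\langle\vartheta_\ell\cup c,c'\rangle\qquad(c\in H,\ c'\in H').
\]
We claim that for all non-zero $c\in H\otimes\bar\F$ and $c'\in H'\otimes\bar\F$, there is such an $\ell$ with $h_\ell(c,c')\neq0$.

The class $c\cup c'$ is locally trivial and $\operatorname{Pic}\Z[1/\Sigma]=0$. So $c\cup c'=de$ for a cochain $e$ on $G_{\Q,\Sigma}$. On $G_{\Q_\ell}$ we have $c=da$ with $a=(\sigma-1)^{-1}c(\sigma)$ and $\sigma=\Fr(\ell)$. Since $\vartheta_\ell$ is trivial at $\Sigma$, Tate's formula for the pairing reduces to
\[
h_\ell(c,c')=\pm\operatorname{inv}_\ell\bigl(\vartheta_\ell\cup(e-a\cup c')\bigr).
\]
This is a non-zero multiple of the value at $\sigma$ of the unramified cocycle $e-a\cup c'$.

Let $L$ be the compositum of $L_n(\mu_F)$ and of the field cut out by $\rhobar$, and let $g,g'\in G_L$. Replacing $\sigma$ by $[g,g']\sigma$ does not change $c(\sigma)$, $c'(\sigma)$ or the conditions on $\ell$. It changes $e(\sigma)$ by
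\begin{equation}\label{EqCommutator}
\pm\bigl(\langle c(g),c'(g')\rangle-\langle c(g'),c'(g)\rangle\bigr).
\end{equation}
The classes $c$ and $c'$ are non-zero on $G_L$. Indeed, in dimension $2$ a central element of $\Gal(L/\Q)$ acts by $-1$, and in dimension $1$ the character is neither $1$ nor $\bar\chi_{\cyc}$. So the vectors $(c(g),c'(g))$ span either the whole of $\bar T\oplus\bar T^*(1)$, or the graph of an isomorphism $\bar T\simeq\bar T^*(1)$. By parity, the second case occurs only in dimension $2$. The isomorphism is then alternating, being invariant under $\SL_2(\F_p)$. In both cases \eqref{EqCommutator} is not identically zero, and Chebotarev's theorem proves the claim.

Add to the datum $\dim H\cdot\dim H'$ primes whose forms span the space of all the $h_\ell$. The linear part of the matrix is then $1$-generic in the sense of \cite{Eis}. Suppose that $\delta\geq0$. For each $c'\neq0$, the condition that $c'$ be in the kernel of the transposed linear matrix has codimension $r+\delta$, and $c'$ varies in $\mathbb P^{r-1}$. So the degeneracy locus has codimension at least $\delta+1$. The case $\delta<0$ is symmetric. The bound passes from initial forms to the ideal of maximal minors, and it survives further enlargements.
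\end{proof}

\subsection{The universal zeta element}
The following is the Euler system half of the ETNC. Statements of this type are proved by Taylor--Wiles systems in \cite{Fo16,Fo25} and by Kolyvagin systems in \cite{BuB}. We need it without restriction on $\Sigma$.

\begin{Prop}\label{PropZeta}
There is a unique $\dd_\Sigma\in\Hecke_{\Sigma,\Iw}$ such that $\dd_\Sigma\cdot\wedge\Mb$ specializes to $\z_\Sigma(x)$ at every classical point. Whether $\dd_\Sigma$ is a unit depends only on $\rhobar$.
\end{Prop}
\begin{proof}
Write $\Hecke_{\Sigma,\Iw}=\Hecke_\Sigma[[t]]$. The map from $H^1(\Gp,T_{\Sigma,\Iw}^*(1))$ to its residual analogue has finite cokernel. So there are two classes $b_1,b_2$ in it whose reductions are independent over $\F((t))$.

Choose a cyclotomic twisting datum which satisfies proposition \ref{PropGeneric} for $\rhobar$ with $\delta=1$ and with $\delta=-1$. Patch over $\Hecke_\Sigma[[t,t_1,\dots,t_d]]$ the global complexes and the images of the classes $\z_{\Sigma\cup Q_n,p}$. Pairing $\wedge\Mb$ and these classes with $b_i$ gives elements $\Xcal_i$ and $Z_i$ of this ring. We have $Z_1\Xcal_2=Z_2\Xcal_1$, as one checks at the classical points of each finite level.

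Modulo the maximal ideal of $\Hecke_\Sigma$, the elements $\Xcal_1,\Xcal_2$ have no common zero at a point of $\bar\Lambda[1/t]$ where both Selmer matrices have maximal rank. So their Koszul complex on $\bar\Lambda[1/t]$ is exact in positive degrees. By dévissage, the same holds on $A[[t,t_1,\dots,t_d]][1/t]$ for every artinian quotient $A$ of $\Hecke_\Sigma$. Hence this ring contains a unique $\dd$ with $Z_i=\dd\Xcal_i$.

Set $t_1=\dots=t_d=0$ and divide by the limit of the Euler factors at $Q_n$, which is a unit. We obtain an element $\dd_\Sigma=\sum_{i\in\Z}c_it^i$ of $\varprojlim_AA((t))$. Its value at a classical point $x$ is $\dd(x)$, because the localization of $\z_\Sigma(x)$ is not torsion. By theorem \ref{TheoKato}, the $c_i$ with $i<0$ vanish on a dense set of points, so they are zero.

Uniqueness follows from density. Finally, $\dd_\Sigma$ is a unit if and only if one $\dd(x)$ is, and $\dd(x)$ does not depend on $\Sigma$.
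\end{proof}

\section{Yoshida lifts at an Eisenstein prime}
\subsection{Statement}
Let $f$ be convenient. Let $j\geq1$ be such that $m=k-2-2j\geq0$, and put $s_1=k-j$ and $s_2=j+1$. We fix the following data.
\begin{enumerate}
\item A finite set $\Sigma$ containing the primes dividing $2Np$, such that $p$ splits in $K=\Q(\sqrt{-D})$, where $D=\prod_{v\in\Sigma^{(p)}}v$.
\item A ring $R=\Ocal/\varpi^h$ and Dirichlet characters $\eta_1,\eta_2$ with values in $R^\times$, unramified outside $\Sigma^{(p)}$, such that $\eta_1\eta_2\eps=1$.
\item A Dirichlet character $\chi$ with values in $\Ocal^\times$, unramified outside $\Sigma^{(p)}$, such that $\chi(-1)=(-1)^j$.
\item An odd prime $\ell_*\in\Sigma^{(p)}$ at which $f$ and $\eta_1$ are unramified, such that $\chi$ sends a generator $\tau$ of tame inertia at $\ell_*$ to a $p$-power root of unity $\zeta\neq1$.
\end{enumerate}
Put $\Psi_i=\chi_{\cyc}^{s_i-1}\eta_i^{-1}$ and $T_i=\rho_f\otimes\Psi_i^{-1}$. Then $\Psi_1\Psi_2=\det\rho_f$. We define $\Sel(T_i)\subset H^1(G_{\Q,\Sigma},T_i)$ by a condition at $p$ only.

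In the ordinary case, let $\alpha_f$ be the unramified quotient of $\rho_f|_{\Gp}$ and let $\beta_f$ be its subcharacter. Fix $\sigma\in\Gp$ and put
\[
\egot_\sigma=(\alpha_f-\beta_f)(\sigma)\cdot(\alpha_f-\Psi_1)(\sigma)\cdot(\alpha_f-\Psi_2)(\sigma).
\]
The condition is that $\egot_\sigma$ kills the image of the class in $H^1(\Gp,\alpha_f\Psi_i^{-1})$.

In the supersingular case, put $\egot_\sigma=1$. Lift $\eta_i|_{\Gp}$ to an unramified character with values in $\Ocal^\times$, and so $T_i|_{\Gp}$ to a crystalline lattice $\tilde T_i$. The condition is that the class comes from $H^1_f(\Gp,\tilde T_i)$.

\begin{Theo}\label{TheoYoshida}
Let $e_i$ be the length of $\Sel(T_i)$, and put $\Kcal_j(\chi)=\Gamma(j)(2\pi i)^{-j}L^{\Sigma^{(p)}}(\chi,j)$. Then $\Lcal_{s_1}(\eta_1)\Lcal_{s_2}(\eta_2)$ divides
\[
\varpi^{e_1+e_2}\,\egot_\sigma\,(1-\zeta)\,\Kcal_j(\chi)\,\Lcal_{k-1}(\eta_1\chi)\,\Lcal_{2j}(\eta_2\chi)
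\]
in $R$.
\end{Theo}
The statement is insensitive to extensions of $\Ocal$. Its proof occupies the rest of this section.

\subsection{Quaternionic forms}
\subsubsection{Modules of forms}
By lemma \ref{LemImage}, there is an element of $G_{\Q^{\mathrm{ab}}}$ which acts on $\rho_f$ by $-\upsilon$. Apply Chebotarev's theorem to its product with $\tau$. We find a prime $q\notin\Sigma$, inert in $K$, such that $\chi(q)=\zeta$ and
\begin{equation}\label{EqQ}
q=\eta_1(q)=\eta_2(q)=1,\qquad\rho_f(\Fr(q))=-\upsilon\qquad\text{over }R.
\end{equation}
Put $S=\Sigma^{(p)}\cup\{q\}$. At $q$, the $T_i$ have no local cohomology, and the Euler factors of the four values of $f$ in theorem \ref{TheoYoshida} are units. The Euler factor of $\Kcal_j(\chi)$ is $1-\zeta$ in $R$.

Let $B\supset K$ be the quaternion algebra ramified at $q$ and $\infty$, with a maximal order $\Ocal_B\supset\Ocal_K$. Identify $B\otimes K$ with $M_2(K)$ so that $K$ is diagonal and $\Ocal_{B,p}=M_2(\Z_p)$. Let $\Ccal(R)$ be the module of locally constant functions $B^\times\backslash\hat B^\times/\Ocal_{B,q}^\times\to R$. As $p\geq5$, stabilizers have order prime to $p$. So forms with values in a $\GL_2(\Z_p)$-lattice $W$ reduce onto $\Hom_{\GL_2(\Z_p)}(W^\vee,\Ccal(R))$.

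Consider the following two sets of newforms unramified outside $S$.
\begin{itemize}
\item The set $\Ycal_1$ of the $f'$ of weight $k$ and character $\eps$ with $\rhobar_{f'}\simeq\rhobar_f$ and $a_p(f')\equiv a_p(f)$.
\item The set $\Ycal_2$ of the cuspidal $g$ of weight $m+2$ and character $\eps^{-1}$ with $\rhobar_g^{\,\mathrm{ss}}=\bar\eta_1\oplus\bar\eta_2\bar\chi_{\cyc}^{m+1}$.
\end{itemize}
Both are finite, since the conductors of the lifts of a residual representation are bounded. Put
\[
w_1=X_1^{m+j}X_2^j\in W_{k-2},\qquad w_2=X_1'^m\in W_m .
\]
Let $W'\subset W_m$ be the span of the $\GL_2(\Z_p)$-translates of $w_2$. Let $W''\subset W_m^\vee$ be the span of the evaluations $\mathrm{ev}_Y$ for $Y\in\Z_p^2$.

Let $\lambda$ be a Hecke character of $K$ which is unramified outside $\Sigma^{(p)}$, extends the central character of $f$, and has the infinity type of $w_1$. For $v\in\Sigma^{(p)}$, we call $\lambda_v$ \emph{deep} if it is non-trivial on the elements of norm $1$, and if $\lambda_v$ (resp.\ $\lambda_v^{-1}$) occurs once in each $\pi(f')_v$ (resp.\ $\pi(g)_v$) and not in its transfer to the division algebra. Every sufficiently ramified $\lambda_v$ is deep \cite{Tun}. We only use characters $\lambda$ which are deep at all $v\in\Sigma^{(p)}$.

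We define four modules of forms on $B^\times$, all spherical outside $S$. Here $\bar\Ycal_i$ is the set of complex conjugate forms.
\[
\begin{array}{c|cccc}
&M_1&M_2&M_1^*&M_2^*\\\hline
\text{values in}&W_{k-2}^\vee&W'^\vee&W_{k-2}^\vee&W''\\
\text{eigenvalues in}&\Ycal_1&\Ycal_2&\bar\Ycal_1&\bar\Ycal_2\\
K_v^\times\ (v\in S)\text{ acts by}&\lambda_v&\lambda_v^{-1}&\lambda_v^{-1}&\lambda_v
\end{array}
\]
Each is a localization of the full module of forms with the same level and central character, hence a direct summand of it. Since $q\equiv1\bmod p$ and the residual representations are unramified at $q$, only twists of the Steinberg representation occur at $q$. These twists are unramified because $\lambda_q$ is.

Put $M=M_1\otimes M_2$ and $M^*=M_1^*\otimes M_2^*$. Let $\Hecke_i$ be the algebra generated on $M_i$ by the $T_v$ with $v\notin S$, including $T_p$. It acts on $M_i^*$ by adjunction. We normalize the invariant pairing on $W_n^\vee$ by $(\mathrm{ev}_X,\mathrm{ev}_Y)=\det(X,Y)^n$. It is integral on $W_{k-2}^\vee\times W_{k-2}^\vee$ and on $W'^\vee\times W''$.

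For a form $\phi$ in $M_i$ or $M_i^*$, the period $P(\phi)\in\Ocal$ is the sum of $\phi(s)(w_i)\lambda(s)^{\mp1}$ over $K^\times\hat\Q^\times\backslash\hat K^\times/K_S^\times\hat\Ocal_K^\times$. We put $P(\phi_1\otimes\phi_2)=P(\phi_1)P(\phi_2)$.

\subsubsection{Toric periods}
Let $\ell\neq p,q$ be an odd prime. Choose $a_n\in B_\ell^\times=\GL_2(\Q_\ell)$ such that
\[
a_n^{-1}(1+\ell^nu\sqrt{-D})a_n=\begin{pmatrix}1&u\\-\ell^{2n}uD&1\end{pmatrix}.
\]
Put $E=\hat\Q^\times K^\times_{S\setminus\{\ell\}}\prod_{v\neq\ell}\Ocal_{K,v}^\times$ and $G_n=K^\times\backslash\hat K^\times/E\,(\Z_\ell+\ell^n\Ocal_{K,\ell})^\times$. The following argument is due to Vatsal \cite{Vat}.

\begin{Lem}\label{LemVatsal}
Let $\lambda_0:K^\times\backslash\hat K^\times\to\F^\times$ be non-trivial on the elements of norm $1$ of $K_2^\times$. Let $\phi\in\Ccal(\F)$ be non-zero and fixed by $\GL_2(\Z_\ell)$, with $E$ acting through $\lambda_0$. Suppose that $\phi$ is a generalized Hecke eigenvector whose residual representation is unramified at $\ell_*$. Then
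\[
\sum_{s\in G_n}\phi(sa_n)(\lambda_0\nu)(s)^{-1}\neq0
\]
for all but finitely many characters $\nu$ of the anticyclotomic $\Z_\ell$-extension, where $\ell^n$ is the conductor of $\nu$.
\end{Lem}
\begin{proof}
We may assume that $\F$ contains exactly $\ell^r>1$ roots of unity of $\ell$-power order. Let $G_{\mathrm{tor}}$ be the torsion subgroup of $\varprojlim G_n$. Suppose that the sum vanishes and that $n$ is large. Multiply it by $(\lambda_0\nu)(s_0)$ and take the trace to $\F$. Only the terms with $\nu(s/s_0)\in\F$ survive, so
\[
\sum_{s\in G_{\mathrm{tor}}}\lambda_0(s)^{-1}\phi'(ss_0a_n)=0\quad\text{for all }s_0\in\hat K^\times,\qquad
\phi'=\sum_{u\in\ell^{-r}\Z/\Z}e(u)\begin{pmatrix}1&u\\0&1\end{pmatrix}\phi .
\]
Here $e$ is one of the finitely many primitive characters of $\ell^{-r}\Z/\Z$.

These characters are permuted transitively by the diagonal torus. So if $\phi'=0$, then $\phi$ is fixed by the unipotent matrices with entry in $\ell^{-1}\Z_\ell$, hence by $\SL_2(\Q_\ell)$. By strong approximation $\phi$ then factors through $\Nrd$, which the hypothesis at $2$ excludes. Thus $\phi'\neq0$.

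All the primes ramified in $K$ lie in $S$. So no non-trivial element of $G_{\mathrm{tor}}$ is represented by an idèle with trivial component at $\ell$. By the theorem of Cornut--Vatsal \cite[Corollary 2.10]{CV}, for large $n$ the families $(ss_0a_n)_s$ take, at the level of $\phi'$, every value allowed by their reduced norms. Varying one coordinate shows that $\phi'$ is constant on each fibre of $\Nrd$ which meets $\hat K^\times a_n$. By the hypothesis at $2$, it is zero there. Hence $\phi'=\pm\phi'\cdot(\chi_K\circ\Nrd)$, where $\chi_K$ is the character of $K$. This is impossible, since $\chi_K$ is ramified at $\ell_*$.
\end{proof}

\subsubsection{Eigenvectors and multiplicity one}
\begin{Prop}\label{PropEigen}
One can choose $\lambda$ so that there is a $\phi^*\in M^*\otimes R$ with $P(\phi^*)\in R^\times$, on which $\Hecke_1\otimes\Hecke_2$ acts through a homomorphism $\xb$ to $R$ satisfying
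\[
\xb(T_v\otimes1)=a_v(f),\qquad\xb(1\otimes T_v)=\eta_1(v)+\eta_2(v)v^{m+1}\qquad(v\notin S).
\]
\end{Prop}
\begin{proof}
Let $\Hcal^q(R)$ be the limit of the groups $H^1(Y(U)_{\bar\F_q},R)$ over the levels prime to $q$. Give these curves the $\F_{q^2}$-structure for which the supersingular points are rational. Its Frobenius $\Phi$ is the square of the usual one times a diamond operator at $q$.

A class fixed by $\Phi$ extends to $Y(U)_{\F_{q^2}}$, uniquely up to a function on the set of components. Evaluating it on the Frobenius elements of the supersingular points gives a $\GL_2(\A^{(q\infty)})$-equivariant map
\begin{equation}\label{EqIhara}
\Hcal^q(R)^{\Phi=1}\longrightarrow\Ccal(R)/\{\text{functions of }\Nrd\},
\end{equation}
compatible with reduction to $\F$. This map is injective. Indeed, a cover of $p$-power degree becomes unramified at the cusps at some higher level. By Ihara's theorem \cite{Ih}, a complete modular curve of full level has no non-trivial unramified cover in which all supersingular points split.

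The conjugate of $f$ gives a saturated plane in $\Hom_{\GL_2(\Z_p)}(W_{k-2},\Hcal^q(R))$. By \eqref{EqQ}, $\Phi$ acts on it as a power of $\upsilon$. We choose a fixed vector which is non-zero modulo $\varpi$.

For the second factor we evaluate Siegel units at supersingular points, as is done in weight $2$ in \cite{DHRV}. Their Kummer classes define an equivariant map $\varphi\mapsto g(\varphi)\in\Hcal^q(R)(1)$ on the Schwartz functions on $(\A^{(q\infty)})^2$ which vanish at $0$, and these classes are Galois invariant. For $w\in W''^\vee$, take $\varphi=\otimes\varphi_v$ as follows.
\begin{itemize}
\item At $p$, $\varphi_p(Y)=w(\mathrm{ev}_Y)\mathbf 1_{\Z_p^2}(Y)$.
\item At $v\in\Sigma^{(p)}\setminus\{\ell_*\}$, $\varphi_v(a,b)=\theta_v(a)\mathbf 1_{\Z_v^\times}(a)\mathbf 1_{C\Z_v}(b)$. Here $\theta$ is an $R$-valued character of parity $(-1)^m$ modulo an integer $C>2$ with exactly these prime factors.
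\item Elsewhere, $\varphi_v=\mathbf 1_{\Z_v^2}$.
\end{itemize}
By the distribution relations, $w\mapsto g(\varphi)$ is an Eisenstein eigenvector of weight $m+2$ for the centre and for all $T_v$ with $v\notin S$. Choose $\theta$, and multiply by a character of the determinant, so that its eigenvalues are adjoint to the required ones. It is then fixed by $\Phi$, by \eqref{EqQ}.

We check that $g(\varphi)\neq0$ in $\Hcal^q(\F)$ when $\varphi_p(a,b)=b^m$, which corresponds to a translate of $w_2$. Modulo $\varpi$, the level of $\varphi$ is $C'=C$ if $m=0$ and $C'=Cp$ otherwise. The normalized Fourier expansion of a modular unit has integral coefficients \cite[Chapter 4]{KL}. So if $g(\varphi)=0$, the coefficient of $e^{2\pi iz/C'}$ in the corresponding product of Siegel units vanishes modulo $p$. This coefficient is $-2$ if $m=0$. Otherwise it is a non-zero multiple of $\sum_{b\bmod p}b^m\otimes\zeta_p^b$ in $\F\otimes\Z[\zeta_p]$. It is non-zero in both cases.

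Apply \eqref{EqIhara} to the two classes, and evaluate them at $w_1$ and $w_2$. Both functions are non-zero modulo $\varpi$, by lemma \ref{LemMonomial} for the first. By strong approximation, the target of \eqref{EqIhara} has no non-zero $\SL_2(\Q_v)$-invariant vector. An infinite-dimensional irreducible $\bar\F$-representation of $\GL_2(\Q_v)$ differs by characters from the reduction of a generic representation. So it contains every sufficiently ramified character of $K_v^\times$ which extends its central character.

Hence, after translating and projecting at the primes of $\Sigma^{(p)}\setminus\{\ell_*\}$, we may assume that the two functions are eigenvectors for $\lambda_v^{-1}$ and $\lambda_v$, with $\lambda_v$ deep, and are still non-zero modulo $\varpi$. These projections are integral because $K_v^\times/\Q_v^\times$ has pro-order prime to $p$.

The $\lambda_v$ extend to a Hecke character of the required type, since ramification at $\ell_*$ is allowed. Twist it by a character $\nu$ given by lemma \ref{LemVatsal} for $\ell=\ell_*$ and for both functions. Translating by $a_n$ and projecting at $\ell_*$ gives $\phi^*$.
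\end{proof}

We fix such a $\lambda$. Let $\mgot_1$ be the maximal ideal of $\Hecke_1$.

\begin{Lem}\label{LemSocle}
The space $(M_1/\varpi)[\mgot_1]$ has dimension at most $1$.
\end{Lem}
\begin{proof}
Let $\pi$ be the analogous space with arbitrary level at $\Sigma^{(p)}$. It is a representation of finite length of $\prod_{v\in\Sigma^{(p)}}\GL_2(\Q_v)$. Since the $\lambda_v$ are deep, the dimension in question is the number of its generic constituents. By the Kirillov model, this number is at most the dimension of the space $\pi'$ of vectors fixed by $\Gamma_1(C)$ and killed by the $U_v$, for a large power $C$ of $D$.

We now use Mazur's argument \cite[\S6]{Rib}. The double points of the fibre at $q$ embed $\pi'$ in the cohomology of the modular curve of level $\Gamma_1(C)\cap\Gamma_0(q)$ with coefficients in $W_{k-2}^\vee\otimes\F$. On the image, $U_q$ and $\Fr(q)$ act by scalars. By lemma \ref{LemMultOne}, the image lies in one copy of the dual of $\rhobar_f$. As $\rhobar_f(\Fr(q))$ is not scalar, $\dim\pi'\leq1$.
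\end{proof}

\subsection{Theta lifts}
\subsubsection{Integrality}
Let $LN$ be the Siegel parabolic subgroup of $\GSp_4$. We consider holomorphic forms of weight $\operatorname{Sym}^m\otimes\det^{j+2}$ with the central character of $f$, spherical outside $S$. Their Fourier coefficients are homogeneous polynomials of degree $m$ in $u=(u_1,u_2)$. We call a form \emph{integral} if its Fourier expansions at all the elements of $L(\A^{(p\infty)})$ have coefficients in $\bar\Z_p[u]$. The classical formulae show that the operators $T(v)$ and $T(v^2)$ preserve integrality for all $v\notin S$, including $v=p$.

Let $V=(B,\Nrd)$, with the action $x\mapsto h_1xh_2^{-1}$ of $B^\times\times B^\times$. Put $x^\circ=(1,\sqrt{-D})\in V^2$ and let $\beta=\diag(1,D)$ be its Gram matrix. We regard $K^\times=\mathrm{GSO}(\beta)$ as a subgroup of $L$. Define a Schwartz function $\varphi$ on $V(\A)^2$ as follows.
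\begin{itemize}
\item At infinity, it is the Gaussian times the pluriharmonic polynomial
\[
\det(Xx_1,Xx_2)^j\bigl(X(u_1x_1+u_2x_2)\,{}^tX'\bigr)^m .
\]
\item At $v\notin S$, it is the characteristic function of $\Ocal_{B,v}^2$.
\item At $v\in S$, it is the characteristic function of $x^\circ+v^a(\Ocal_{K,v}\oplus\Ocal_{K,v}\mathbf j)^2$, where $B=K\oplus K\mathbf j$ orthogonally and $a$ is large.
\end{itemize}
For $v\in S$, the elements of $\SO(V_v)$ which move $x^\circ$ within the support of $\varphi_v$ form a compact open subgroup $C_v$ fixing $\varphi_v$. As $a$ grows, $C_v$ shrinks to the diagonal torus $K_v^\times/\Q_v^\times$. So we may assume that $C_v$ fixes $M$.

Give volume $1$ to the $C_v$, to the maximal compact subgroups outside $S$ and to $\SO(V)(\mathbb R)$. Let $\Theta(\phi)$ be the similitude theta lift of $\phi\in M\otimes\C$. It is a cusp form, and $K_S^\times$ acts on it through $\lambda$. In all integrals over similitude groups, the pro-$2$ group $\Q^\times\A^{\times2}\backslash\A^\times$ has volume $1$. Integration then gives a pairing $[\ ,\ ]:M\times M^*\to\Ocal$.

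The next proposition adapts the method of Hsieh--Namikawa \cite{HN1}.

\begin{Prop}\label{PropInjective}
If $\phi\in M[1/p]$ and $\Theta(\phi)$ is integral, then $\phi\in M$.
\end{Prop}
\begin{proof}
Suppose not. The elements of $M$ whose lift is divisible by $\varpi$ then have a non-zero image in $M/\varpi$, stable under the Hecke algebra of $\GSp_4$. The image of this algebra in $\Hecke_1\otimes\Hecke_2$ contains the traces of the first factor, because $\rhobar_f$ has no constituent in common with the second. Also $T(p)\equiv T_p\otimes1\bmod p$. So this image contains a non-zero vector killed by $\mgot_1$. By lemma \ref{LemSocle}, that vector is a pure tensor $\phi_1\otimes\phi_2$. The functions $\phi_i(w_i)$ are non-zero, by lemma \ref{LemMonomial} and by the definition of $W'$.

Choose a prime $\ell\notin S\cup\{p\}$. Consider the Fourier coefficient indexed by the Gram matrix of $(1,\ell^n\sqrt{-D})$, at $s_0\in\hat K^\times\subset L(\A^{(\infty)})$. On $K^2$, the archimedean polynomial is
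\[
(z_1\bar z_2-z_2\bar z_1)^j(X_1X_2)^j(X_1X_1'z_u+X_2X_2'\bar z_u)^m,\qquad z_u=u_1z_1+u_2z_2 .
\]
Here $z_u$ and $\bar z_u$ form a $p$-integral basis of the linear forms in $u$. The coefficient of $z_u^m$ is a unit times $w_1\otimes w_2$.

At $\ell$, the condition on $(h_1,h_2)\in\SO(V_\ell)$ is that $h_1^{-1}h_2$ and $h_1^{-1}\ell^n\sqrt{-D}\,h_2$ be integral. It says that $h_1$ and $h_2$ define the same lattice, and that this lattice is stable under the order of conductor $\ell^n$. Subtracting the coefficient of index $n-1$, suitably normalized by a power of $\ell$, we get
\[
\sum_{s\in G_n}\phi_1(s_0sa_n)(w_1)\,\phi_2(sa_n)(w_2)=0\qquad\text{for all }s_0\text{ and }n\geq1 .
\]
Summing over $s_0$ against $(\lambda\nu)^{-1}$ gives a product of two sums as in lemma \ref{LemVatsal}. For almost all $\nu$ neither vanishes, a contradiction.
\end{proof}

\subsubsection{Two inner products}
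Let $\theta_\lambda$ be the genus $2$ theta lift of $\lambda$ from the plane $K$. We use the restriction to $K^2$ of the finite part of $\varphi$ and the polynomial $z_u^m$, and we give volume $1$ to maximal compact subgroups. This form has weight $\operatorname{Sym}^m\otimes\det$ and is integral.

Let $E$ be the Siegel Eisenstein series of weight $j+1$ and character $\chi\chi_K$ with the following sections. Outside $S$ they are spherical. At $v\in S$ the section is supported on $LN\bar N_v$ and equals $1$ on $\bar N_v$, where $\bar N_v$ is a sufficiently small open subgroup of the opposite unipotent radical, normalized by $K_v^\times$. We multiply $E$ by
\[
\pi^{-3j-1}\,\Gamma(2j+1)\Gamma(j)\,L^S(\chi\chi_K,j+1)L^S(\chi^2,2j).
\]

Then $E$ is holomorphic and integral. Indeed, it is a translate under $\GSp_4(\Q_S)$ of a series whose sections at $S$ are supported in the big cell. Since $\chi^2\neq1$, the latter has only positive definite Fourier coefficients. The coefficient of index $\beta'$ is $L((\chi\chi_K\chi_{\beta'})^{-1},1-j)$ times Euler factors at $S$, normalized Siegel series and units \cite[\S18]{Sh97}. Here $\chi_{\beta'}$ is the character of $\Q(\sqrt{-\det\beta'})$. The $L$-value is $p$-integral because the character is ramified at $\ell_*$. Integrality passes to translates by the $q$-expansion principle \cite[V.1]{FC}.

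Put $\xi=\theta_\lambda E$, an integral form. Let $\Kcal$ be $\Kcal_j(\chi)$ with its Euler factor at $q$ removed. In the classical normalization of Rankin--Selberg $L$-functions, put
\begin{align*}
\Acal(f',g)&=\pi^{1-k-2j}\,\Gamma(k-1)\Gamma(2j)\,L^S(f'\times g\times\chi,k-1),\\
\Bcal(f',g)&=\pi^{-1-k}\,\Gamma(k-j)\Gamma(j+1)\,L^S(f'\times g,k-j).
\end{align*}
On $\mathrm{Sp}_4(\A)$ we use the measure of an integral gauge form at $S\cup\{\infty\}$, and give volume $1$ to $\mathrm{Sp}_4(\Z_v)$ elsewhere. This is $\zeta^S(2)\zeta^S(4)$ times the Tamagawa measure. The hermitian norm on polynomials in $u$ satisfies $\|u_1^m\|=1$.

\begin{Prop}\label{PropInner}
Let $\phi\in M\otimes\C$ belong to the pair $(f',g)$, and let $\phi'\in M\otimes\C$. Then
\[
\langle\Theta\phi',\Theta\phi\rangle\doteq\pi^3\,\Bcal(f',g)\,[\phi',\bar\phi],\qquad
\langle\xi,\Theta\phi\rangle\doteq\pi^3\,\Acal(f',g)\,\Kcal\,P(\bar\phi),
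\]
with units independent of $\phi$, $\phi'$, $f'$ and $g$.
\end{Prop}
\begin{proof}
We ignore roots of unity and half-integral powers of the primes in $S$.

By the Rallis inner product formula (\cite{GQT}; see \cite{GI,HN2} for this dual pair), the first product is $L^S(f'\times g,k-j)$ times
\[
\int\langle h\varphi,\varphi\rangle\,[h\phi',\bar\phi]\,dh,
\]
the integral being over $\SO(V)$ at $S\cup\{\infty\}$. The denominator $\zeta^S(2)\zeta^S(4)$ is absorbed by our measure. Passing from $\mathrm O(V)$ to $\SO(V)$ costs a power of $2$, because a reflection exchanges two factors of different weights.

At $v\in S$, the integrand is supported on $C_v$. The local factor is the volume of the support of $\varphi_v$, a power of $v^{1/2}$. At infinity, by Schur's lemma the factor can be computed at $X=X'=(1,0)$. It is
\[
\int_{\C^4}|z_1z_2'-z_2z_1'|^{2j}(|z_1|^2+|z_2|^2)^me^{-4\pi(|z|^2+|z'|^2)}dz\,dz'\doteq\pi^{2-k}\,j!\,(m+j+1)!,
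\]
as one sees by integrating over $z'$ first. This proves the first formula.

The second product is the integral of Andrianov--Kalinin and Piatetski-Shapiro--Rallis \cite{PSR}, taken at the holomorphic point by analytic continuation. It unfolds to an integral over $N(\A)\backslash\mathrm{Sp}_4(\A)$ of the $(\beta,\lambda)$-Bessel coefficient of $\Theta\phi$. By \cite{PSR}, the places outside $S$ contribute
\[
\frac{L^S(\chi,j)\,L^S(f'\times g\times\chi,k-1)}{L^S(\chi\chi_K,j+1)\,L^S(\chi^2,2j)}.
\]
At $v\in S$, the integrand is supported and constant on $NL_v\bar N_v$, where $L_v=1+v^aM_2(\Z_v)\subset L$. The local factor is a power of $v$.

At infinity, the gauge measure is $\pi^3\,dX\,dY/\det Y^3$ up to a power of $2$. After changing variables so that $\beta=1$, the vector $z_u$ is isotropic. The coefficient of $z_u^m$ is therefore multiplied by
\[
\int_{Y>0}(\tr Y/2)^m\det Y^{j-1}e^{-4\pi\tr Y}dY\doteq\pi^{2-k}\,\frac{\Gamma(2j)\Gamma(k-1)}{\Gamma(2j+1)} .
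\]
The computation in proposition \ref{PropInjective}, with $n=0$, shows that this coefficient of the Bessel period is $P(\phi)$ up to a unit. Multiplying by the normalizing factor of $E$ gives the second formula.
\end{proof}

\subsubsection{Rankin--Selberg values over the Hecke algebra}
\begin{Lem}\label{LemRankin}
There are non-zero numbers $\Omega(f')$ and elements $\mathbf A,\mathbf B$ of $\Hecke_1\otimes\Hecke_2$ whose values at $(f',g)$ are $\Acal(f',g)/\Omega(f')$ and $\Bcal(f',g)/\Omega(f')$, and such that
\[
\xb(\mathbf A)\doteq\Lcal_{k-1}(\eta_1\chi)\Lcal_{2j}(\eta_2\chi),\qquad\xb(\mathbf B)\doteq\Lcal_{s_1}(\eta_1)\Lcal_{s_2}(\eta_2).
\]
\end{Lem}
\begin{proof}
Write $f'^{[S]}$ for $f'$ with its Euler factors at $S$ removed. Let $C$ be a large power of $Dq$. Let $\mathfrak h$ be the local factor at $f^{[S]}$ of the full Hecke algebra of $S_k(\Gamma_0(C),\eps)$. It maps to $\Hecke_1$, with $U_v\mapsto0$.

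By lemma \ref{LemMultOne} and Poincaré duality, both signed parts of the Betti cohomology are free of rank $1$ over $\mathfrak h$, and they are dual to each other. So $\mathfrak h$ is Gorenstein, and the module $\mathcal S$ of integral cusp forms is free as well. Compare generators as in \cite{Hi81}. This gives an isomorphism $\mathcal S\simeq\mathfrak h$ whose value at $f'$ is
\[
\mathbf h\longmapsto(\mathbf h,f'^{[S]})/\Omega(f').
\]
Here $(\ ,\ )$ is the Petersson product twisted by the Atkin--Lehner involution, and $\Omega(f')$ is the product of the two integral periods of $f'^{[S]}$. In particular $\Omega(f)\doteq\Omega^+\Omega^-$.

Let $g$ be any integral modular form of weight $m+2$, character $\eps^{-1}$ and fixed level, whose Fourier expansion is supported on the integers prime to $S$. The numbers $\Acal(f',g)$ and $\Bcal(f',g)$ extend linearly to such $g$ through their Dirichlet series. By \cite[Theorem 2]{Sh76}, they are $(\mathbf h,f'^{[S]})$ up to fixed units, where $\mathbf h$ is the Atkin--Lehner transform of
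\[
(g\otimes\chi)E_{2j},\qquad\text{respectively}\qquad\operatorname{Hol}(g\,\delta^{j-1}E_2).
\]
Here $E_{2j}$ and $E_2$ are Eisenstein series normalized by their Dirichlet $L$-values, hence integral. The series $E_2$ is nearly holomorphic, and $\delta$ is the Maass--Shimura operator.

The component of $\mathbf h$ at $\mathfrak h$ is integral. If $k\leq p+1$, this is because the denominators of holomorphic projection involve only primes less than $k-1$. In the ordinary case, it is because $\operatorname{Hol}(G)$ has the same ordinary projection as the $p$-adic form attached to $G$ \cite{Hi85}.

We thus have two linear maps from integral forms $g$ to $\mathfrak h$. Apply them to $\sum_{(n,S)=1}T_ne^{2\pi inz}$, which has coefficients in $\Hecke_2$, to obtain $\mathbf A$ and $\mathbf B$. The image of this form under $\xb$ is also a specialization of the Eisenstein series without Euler factors at $S$ over a group ring. On the latter, the two maps evaluated at $f$ give the stated products, as one checks character by character.
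\end{proof}

\subsection{Galois representations}
\subsubsection{The local condition in the supersingular case}
Assume here that $f$ is supersingular. Call a crystalline representation of $\Gp$ \emph{allowed} if it is a direct sum of four-dimensional representations with the following properties.
\begin{itemize}
\item Their Hodge--Tate weights are $0,j,k-1-j,k-1$.
\item Their slopes lie strictly between $0$ and $k-1$.
\item Their semisimplified reduction is $\rhobar_f\oplus\bar\Psi_1\oplus\bar\Psi_2$.
\end{itemize}

\begin{Lem}\label{LemLocal}
If an extension of $\Psi_i$ by $\rho_f\otimes R$ is a subquotient of a lattice in an allowed representation, then its class comes from $H^1_f(\Gp,\tilde T_i)$.
\end{Lem}
\begin{proof}
Such classes form a submodule of $H^1(\Gp,T_i)\simeq R^2$ which contains the free module $H^1_f(\Gp,\tilde T_i)\otimes R$ of rank $1$. It suffices to show that its socle has dimension at most $1$. If not, some subquotient of the reduction of an allowed lattice is an extension of $\bar\Psi_i^{\oplus2}$ by $\rhobar_f$ given by two independent classes.

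Since $k-1\leq p$, the reduction of the Breuil--Kisin module of this lattice is strongly divisible, with weights equal to the Hodge--Tate weights \cite{GLS}. By \cite[\S5.4]{Bar}, its subquotients are strongly divisible, exact sequences of them are strict, and weights add up.

The condition on slopes excludes constituents all of whose weights are $0$, or all $k-1$. So the constituents of rank $1$ use up all the weights $j$ and $k-1-j$, and those of rank $2$ have weights $0$ and $k-1$. The weight $a\in[1,p-1]$ of a constituent of rank $1$ is determined by its character. Our extension thus comes from a strict extension of $\mathfrak P^{\oplus2}$ by $\mathfrak M$. Here $\mathfrak P$ has rank $1$ and Frobenius $cu^a$ with $0<a<k-1$, and $\mathfrak M$ has weights $0$ and $k-1$.

Put $F^a=\{x\in\mathfrak M:\varphi(x)\in u^a\mathfrak M\}$, which has codimension $1$ in $\mathfrak M$. Strict extensions of $\mathfrak P$ by $\mathfrak M$ are classified by the cokernel of
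\[
c^{-1}u^{-a}\varphi-1:F^a\to\mathfrak M .
\]
This map is injective, and it is bijective on $u^2\mathfrak M$. So its cokernel has dimension $1$. Hence a non-zero combination of the two classes splits over $\Q_p(p^{1/p^\infty})$. But restriction to this field is injective on $H^1(\Gp,\bar T_i)$, by \cite[Lemma 5.4.2]{GLS2} applied over the unramified quadratic extension.
\end{proof}

\subsubsection{The congruence operator}
Choose a level which fixes $\xi$ and $\Theta(M)$. Consider the Hecke algebra on holomorphic forms of this level generated by the $T(v)$ and $T(v^2)$ with $v\notin S$. Let $\Hecke$ be its local factor acting on $\Theta(M)$. It is reduced, and it maps to $\Hecke_1\otimes\Hecke_2$. Let $I$ be the kernel of $\xb:\Hecke\to R$.

The residual representation of $\Hecke$ is $\rhobar_f\oplus\bar\Psi_1\oplus\bar\Psi_2$. It is not the sum of a two-dimensional representation and of a twist of it, so all the forms in this factor are cuspidal. Each eigenform $\Pi$ has a four-dimensional representation $\rho_\Pi$, which is pure unless $\Pi$ is CAP \cite{We05}. It is crystalline at $p$ with weights $0,j,k-1-j,k-1$, and its Frobenius polynomial is the Hecke polynomial \cite{Urb}. The trace takes values in $\Hecke$ and is congruent to $\tr\rho_f+\Psi_1+\Psi_2$ modulo $I$.

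\begin{Prop}\label{PropOperator}
There is an element $\mathbf t\in\Hecke$ such that $\xb(\mathbf t)$ divides $\varpi^{e_1+e_2}\egot_\sigma$, and such that $\mathbf t\xi\in\Theta(M\otimes\C)$.
\end{Prop}
\begin{proof}
\emph{Extensions.} The characters $\bar\Psi_1$ and $\bar\Psi_2$ are distinct, since their product is odd. So the image $\Rcal$ of $\Hecke[G_\Q]$ is a generalized matrix algebra \cite[\S1.4]{BC}. Index its blocks by $0,1,2$, with $0$ corresponding to $\rhobar_f$. Its off-diagonal entries are fractional ideals $\Rcal_{ab}$, and $\Rcal_{ab}\Rcal_{ba}\subset I$. Put
\[
N_1=\Rcal_{01}/(\Rcal_{02}\Rcal_{21}+I\Rcal_{01}),\qquad N_2=\Rcal_{02}/(\Rcal_{01}\Rcal_{12}+I\Rcal_{02}).
\]
By \cite[Theorems 1.5.5 and 1.5.6]{BC}, $\Hom(N_i,R)$ embeds in $H^1(G_{\Q,\Sigma\cup\{q\}},T_i)=H^1(G_{\Q,\Sigma},T_i)$, and each extension so obtained is a quotient of $\Rcal$.

We claim that these classes lie in $\Sel(T_i)$. In the supersingular case, $T(p)$ is not a unit, so the sum of the $\rho_\Pi$ is allowed and lemma \ref{LemLocal} applies.

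In the ordinary case, the Hecke polynomial at $p$ has a unique unit root in $\Hecke$. It gives an unramified quotient $\alpha$ of every $\rho_\Pi|_{\Gp}$, with $\xb(\alpha)=\alpha_f$. Let $Q_\sigma(Z)\in\Hecke[Z]$ be the characteristic polynomial of $\sigma$ divided by $Z-\alpha(\sigma)$. Then
\[
Q_\sigma(\sigma)(\sigma'-\alpha(\sigma'))=0\quad\text{in }\Rcal,\quad\text{for all }\sigma'\in\Gp .
\]
Consider the push-out of our extension along $\rho_f\to\alpha_f$. On it, $Q_\sigma(\sigma)$ is therefore a $\Gp$-map onto a submodule of $\alpha_f$, and it restricts to $\egot_\sigma$ on $\alpha_f$. This proves the claim.

\emph{The operator.} It follows that $N_i$ has length at most $e_i$. Choose generators of $\Rcal_{01}$ and $\Rcal_{02}$ adapted to cyclic decompositions of $N_1$ and $N_2$. They satisfy a square system of linear relations. Its two diagonal blocks are congruent modulo $I$ to diagonal matrices of determinants $\varpi^{\operatorname{length}N_i}$, and its other two blocks have entries in $\Rcal_{21}$ and $\Rcal_{12}$. Each term of its determinant $\mathbf t_0$ involves equally many entries of these last two blocks. So $\mathbf t_0$ lies in $\Hecke$, and $\xb(\mathbf t_0)$ divides $\varpi^{e_1+e_2}$. Moreover $\mathbf t_0$ kills $\Rcal_{01}$ and $\Rcal_{02}$.

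In the ordinary case, let $\mathbf t_1\in\Hecke$ be the determinant of $\alpha(\sigma)-\sigma$ on the blocks $1$ and $2$. Then $\xb(\mathbf t_1)$ divides $\egot_\sigma$. In the supersingular case, let $\mathbf t_1=1$. Put $\mathbf t=\mathbf t_0\mathbf t_1$.

\emph{The surviving forms.} Let $\Pi$ be a cuspidal representation with $\mathbf t(\Pi)\neq0$ in which $\xi$ has a non-zero component $\xi_\Pi$. Then $\rho_\Pi^{\mathrm{ss}}=\rho_1\oplus\rho_2$ with $\rhobar_1=\rhobar_f$.

If $\rho_2$ is reducible, it is not pure, so $\Pi$ is of Saito--Kurokawa type. The Bessel characters of such a representation are trivial on the elements of norm $1$ \cite{PS}. This is incompatible with the equivariance of $\xi$ described below.

Otherwise $\rho_1$ and $\rho_2$ are irreducible, odd and geometric with distinct weights, hence modular \cite{Pan}. So $\Pi$ is endoscopic. Suppose that $\rho_2$ has the weights $0$ and $k-1$. In the ordinary case, $\alpha$ would be a constituent of $\rho_2|_{\Gp}$, and $\mathbf t_1(\Pi)$ would vanish. In the supersingular case, $\rhobar_2|_{\Gp}$ would be irreducible. Both are impossible, so $\Pi$ is attached to a pair in $\Ycal_1\times\Ycal_2$. By \cite[Theorem 5.2]{We09}, it has multiplicity one and is a theta lift from a definite quaternion algebra $B'$, unramified outside $S$.

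For $v\in S$, the orbit of $\beta$ under $L_v$ is a coset of a lattice. Let $N_v\subset N(\Q_v)$ be the dual lattice. By construction, $\xi$ is an eigenvector of $K_v^\times L_vN_v$ for the character given by $\lambda_v$ and $\beta$. In any smooth representation, this eigenspace injects into the $(\beta,\lambda_v)$-Bessel module, because $L_v$ is transitive on the characters of $N(\Q_v)$ which agree with $\beta$ on $N_v$.

The Bessel module of $\Pi_v$ is the tensor product of the $\lambda_v$-eigenspace and the $\lambda_v^{-1}$-eigenspace of the two representations of $B_v'^\times$ \cite{PT}. So it has dimension at most $1$. As the $\lambda_v$ are deep, $B'$ splits at $\Sigma^{(p)}$, and hence $B'=B$. Moreover $M\otimes\C$ contains a non-zero vector $\phi$ belonging to this pair. Its lift is non-zero by proposition \ref{PropInjective}, and it lies in the same line as $\xi_\Pi$.
\end{proof}

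\subsection{Proof of theorem \ref{TheoYoshida}}
The form $\mathbf t\xi$ is integral. By propositions \ref{PropOperator} and \ref{PropInjective}, after enlarging $\Ocal$ it equals $\Theta(\phi')$ with $\phi'\in M$. Pair it with the lifts of eigenvectors. By proposition \ref{PropInner} and lemma \ref{LemRankin},
\[
[\phi',\mathbf B\phi]\doteq\Kcal\,P(\mathbf t\mathbf A\phi)\qquad\text{for all }\phi\in M^*,
\]
with a unit independent of $\phi$. Both sides are integral linear forms, so the identity extends to $M^*\otimes R$. On the vector $\phi^*$ of proposition \ref{PropEigen}, it reads
\[
\xb(\mathbf B)\,[\phi',\phi^*]\doteq(1-\zeta)\,\Kcal_j(\chi)\,\xb(\mathbf t)\,\xb(\mathbf A).
\]
This is the required divisibility.\qed

\section{Main results and their proofs}
\subsection{The main theorem}
\subsubsection{Statement}
\begin{Theo}\label{TheoCorps}
Let $p\geq5$ and let $\rhobar$ satisfy hypotheses \ref{HypImage} and \ref{HypLocal}. Then $\dd_\Sigma$ is a unit for every $\Sigma$. Equivalently, conjecture \ref{ConjETNC} holds.
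\end{Theo}

\begin{Cor}\label{CorKato}
Let $f$ be a newform of weight at least $2$ such that $\rhobar_f$ satisfies these hypotheses. Then \cite[Conjecture 12.10]{Ka04} holds for $f$. More generally, for every finite abelian extension $L/\Q$, the ETNC holds for $f$ with coefficients in $\Ocal[\Gal(L/\Q)][[\Gamma]]$.
\end{Cor}
\begin{proof}
Each local factor of $\Ocal[\Gal(L/\Q)]$ is reduced, and its points correspond to twists of $f$. So it receives a homomorphism from the Hecke algebra of a twist of $\rhobar_f$. Specialize the basis $\z_{\Sigma,\Iw}$. The first assertion is the case $L=\Q(\mu_p)$.
\end{proof}

Theorem \ref{TheoIntro} follows. For these forms, the second assertion answers the question on group algebras raised at the end of \cite{Fo16}.

\subsubsection{Examples}
Hypothesis \ref{HypLocal} holds whenever $\det\rhobar$ is an odd power of $\bar\chi_{\cyc}$ on inertia at $p$. So corollary \ref{CorKato} applies to all Dirichlet twists of an elliptic curve over $\Q$, at every $p\geq5$ at which its residual representation is surjective, whatever the reduction at $p$. It also applies to all twists of Ramanujan's form $\Delta$ at every $p\notin\{2,3,5,7,23,691\}$. This includes the non-ordinary prime $p=2411$, although $\Delta$ has no Steinberg prime.

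\subsection{Proof of the main theorem}
\subsubsection{Choice of a classical point}
\begin{Lem}\label{LemChoice}
It suffices to treat the case $\rhobar=\rhobar_f(1-s)$, where $f$ is convenient, $s\in\{k-j,j+1\}$ and $k\geq2j+2\geq4$, with $j\geq2$ in the ordinary case.
\end{Lem}
\begin{proof}
If $\rhobar|_{\Gp}$ is reducible, choose $j\geq2$ such that $\rhobar(j)|_{\Gp}$ has an unramified quotient. By \cite{KW,Edi} and Hida theory, $\rhobar(j)$ comes from ordinary newforms of level prime to $p$ and of arbitrarily large weight.

Otherwise, inertia acts through $\omega_2^{a-pb}$ and its conjugate, where $\omega_2$ is a fundamental character and $1\leq a,b\leq p$. Conjugation replaces $(a,b)$ by $(p+1-b,p+1-a)$, and $a+b\neq p+1$. So we may assume that $a+b\leq p$. Then $\rhobar(b)=\rhobar_f$ with $f$ of level prime to $p$ and weight $k=a+b+1$. If $a\neq b$, take $j=\min(a,b)$.

If $a=b$, then $\det\rhobar$ is unramified at $p$. The determinant of $\rhobar^*(1)$ is ramified at $p$, so $\rhobar^*(1)$ falls under the previous case. The value $L(f,s)$ at $s=(k+1)/2$ is non-zero, and so is the dual value. After a twist by a tame character of $p$-power order, we may assume that no Euler factor at $\Sigma$ vanishes at either point. The value of $\dd_\Sigma$ at each of these two points is then a unit if and only if the Bloch--Kato conjecture holds there. The two conjectures are equivalent by the compatibility with the functional equation \cite{FP}, which is known for crystalline representations \cite{BB}.
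\end{proof}

\subsubsection{The divisibility over the patched ring}
Let $f$ be convenient. Let $F$ be a multiple of $12N$ prime to $p$, and let $\Sigma$ be the set of primes dividing $Fp$. After multiplying $F$ by one more prime if necessary, $p$ splits in the field $K$ attached to $\Sigma$. This remains true when auxiliary primes are added. We use non-cyclotomic twisting data.

Let $\psi$ be a character modulo $F$. Divide the group ring elements of section 2.1.2 by the equivariant Gauss sums of $Q_n$, which are units. They then lie in $\Lambda_n$, and we denote their patching by $\Lcal_s(\psi)\in\Lambda$. The Euler factors at $\Sigma^{(p)}$ are non-zero modulo $\varpi$, and those at $Q_n$ are units. So $\Lcal_s(\psi)\notin\varpi\Lambda$ whenever the value at $\psi$ for some smaller $\Sigma$ is a unit.

Let $T=\rho_f(1-s)\otimes\psi$. We define a submodule $\Ncal(T)$ of $H^1(\Gp,(T\otimes\Ocal[[t]])^*(1))$. For $e\in D_{\mathrm{cris}}(T^*(1)[1/p])$, the crystalline classes $\exp((1-\varphi)^{-1}e)$ are defined for every unramified twist by the fundamental exact sequence. They have bounded denominators in the unramified tower. So a $p$-power multiple of them is a class $b^\circ$ over $\Ocal[[t]]$.
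\begin{itemize}
\item In the ordinary case, let $T^-$ be the rank one quotient of $T|_{\Gp}$ given by $\alpha_f$. We take for $e$ a basis of $D_{\mathrm{cris}}((T^-)^*(1)[1/p])$, and for $\Ncal(T)$ the image of the cohomology of $(T^-\otimes\Ocal[[t]])^*(1)$.
\item In the supersingular case, the $H^1$ is free of rank $2$. We take for $e$ a basis of $\mathrm{Fil}^0$, and for $\Ncal(T)$ the saturation of the line spanned by $b^\circ$.
\end{itemize}
In both cases, $\Ncal(T)$ contains $b^\circ$ and an element $b'$ which is not torsion modulo $\varpi$.

Cup product with $b\in\Ncal(T)$ adds a row to the patched matrix $\Mb$ of $T$. Put
\[
\Xcal(b)=\det\binom{\Mb}{b}=\pm\langle\wedge\Mb,b\rangle\in\Lambda .
\]
By proposition \ref{PropGeneric} with $\delta=0$, we can choose the twisting datum with two properties. First, $\Xcal(b')\notin\varpi\Lambda$ for all $\psi$ and $s$. Second, the patched $H^2$ of every even test character is a torsion $\bar\Lambda$-module. Let $\iota$ be the involution $1+t_i\mapsto(1+t_i)^{-1}$ of $\Lambda$.

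\begin{Prop}\label{PropPatched}
Let $1\leq j\leq k/2-1$. Let $\psi_1,\psi_2,\chi$ be characters modulo $F$ such that $\psi_1\psi_2\eps=1$, $\chi(-1)=(-1)^j$ and $\chi$ is odd at $2$. Assume that $\Lcal_{k-1}(\psi_1\chi)$ and $\Lcal_{2j}(\psi_2\chi)$ are non-zero modulo $\varpi$. Then
\[
\Lcal_{s_1}(\psi_1)\,\Lcal_{s_2}(\psi_2)^\iota\quad\text{divides}\quad\Xcal(b_1)\,\Xcal(b_2)^\iota
\]
for all $b_i\in\Ncal(\rho_f(1-s_i)\otimes\psi_i)$. In particular, $\Lcal_{s_1}(\psi_1)$ and $\Lcal_{s_2}(\psi_2)$ are non-zero modulo $\varpi$.
\end{Prop}
\begin{proof}
Let $y$ be a point of $\Lambda$ with values in a finite extension of $\Ocal$. For any $h$, it defines a Dirichlet character modulo $\varpi^h$ at each large level $n$. Add one more sequence of auxiliary primes $\ell_*$ to the datum, and extend $y$ trivially in this direction. Let $\kappa$ be a torsion point of the enlarged ring, non-trivial in the new direction. We apply theorem \ref{TheoYoshida} to $\eta_1=\psi_1y$, $\eta_2=\psi_2y^{-1}$ and the character $\chi\kappa$.

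We first show that the auxiliary factor can be made arbitrarily small. As functions of $\kappa$, the factors $\Lcal_{k-1}(\psi_1\chi)(y\kappa)$, $\Lcal_{2j}(\psi_2\chi)(y^{-1}\kappa)$ and $1-\zeta$ are power series with non-zero reduction. By the theorem of Mazur--Wiles \cite{MW}, $\Kcal_j(\chi\kappa)$ divides the product of its Euler factors at $\Sigma^{(p)}$ and of the Fitting ideal of the global $H^2$ of the even character $\Ocal(j)\otimes(\chi\kappa)^{-1}$. In the limit, this product is also the value at $\kappa$ of a power series with non-zero reduction. By lemma \ref{LemSmall}, all four factors have arbitrarily small valuation for a suitable $\kappa$.

Next we bound the Selmer groups. Suppose that $t(y)$ avoids the finitely many zeros of a suitable non-zero element of $\Ocal[[t]]$. Then $b_i$ is crystalline at $y$ in the supersingular case. In both cases, $\egot_\sigma\Sel(T_i)$ is orthogonal to $b_i$, so it lies in the kernel of the square matrix defining $\Xcal(b_i)$. Moreover $\Sel(T_i)$ is generated by at most $r+1$ elements, where $r$ is the number of rows of $\Mb$.

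Let $n$ and then $h$ tend to infinity, and let $\kappa$ vary. We obtain
\[
v_p\bigl(\Lcal_{s_1}(\psi_1)\Lcal_{s_2}(\psi_2)^\iota(y)\bigr)\leq v_p\bigl(\Xcal(b_1)\Xcal(b_2)^\iota\,\egot_\sigma^c(y)\bigr),
\]
where $c$ is independent of $y$ and $\egot_\sigma$ is regarded as an element of $\Ocal[[t]]$. By continuity, this holds for all $y$. Since $\Lambda$ is factorial, it gives the divisibility up to $\egot_\sigma^c$.

In the ordinary case, the $\egot_\sigma$ have no common prime factor. Indeed, $\egot_\sigma$ is a non-zero constant if $\sigma$ lies in inertia and $\chi_{\cyc}(\sigma)=1+p$. It is non-zero modulo $\varpi$ if $\bar\alpha_f(\sigma)\neq\bar\beta_f(\sigma)$ and $\sigma$ acts non-trivially on $\F[[t]]$. Such a $\sigma$ exists by hypothesis \ref{HypLocal}.

The last assertion follows by taking $b_i=b'$.
\end{proof}

\subsubsection{Non-vanishing modulo $p$}
\begin{Prop}\label{PropMidpoint}
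Let $1\leq j\leq k/2-1$, and let $\psi_1,\psi_2$ have conductors prime to $p$, with $\psi_1\psi_2\eps=1$. Then one can choose $F$ and $\chi$ so that the hypotheses of proposition \ref{PropPatched} hold.
\end{Prop}
\begin{proof}
Let $\epsilon_4$ and $\epsilon_3$ be the quadratic characters of conductors $4$ and $3$. By lemma \ref{LemSeed}, there is a character $\chi$, equal to $\epsilon_4\epsilon_3^{j+1}$ times a character of odd order, such that the value $\Lcal_{2j}(\psi_2\chi)$ is a unit. Put $\psi=\psi_1\chi$. It remains to arrange that $\Lcal_{k-1}(\psi)\notin\varpi\Lambda$.

By the same lemma, there are characters $\alpha_1,\beta_1,\alpha_2,\beta_2$ of pairwise coprime odd orders such that the values $\Lcal_{k-1}(\psi\alpha_i)$ and $\Lcal_2((\psi\beta_i\eps)^{-1})$ are units. Choose $F$ divisible by all the conductors involved. Among the characters modulo $F$, put
\[
S_1=\{\alpha:\Lcal_{k-1}(\psi\alpha)\notin\varpi\Lambda\},\qquad S_2=\{\beta:\Lcal_2((\psi\beta\eps)^{-1})\notin\varpi\Lambda\}.
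\]
Then $\alpha_i\in S_1$ and $\beta_i\in S_2$.

Apply proposition \ref{PropPatched} with $j=1$, first character $\psi\gamma$ and auxiliary character $\alpha/\gamma$. It gives the following rule. If $\alpha\in S_1$, $\beta\in S_2$ and $\gamma^2=\alpha\beta$, and if $\alpha/\gamma$ is $\epsilon_4$ times a character of odd order, then $\gamma\in S_1\cap S_2$.

Let $\alpha\in S_1$ and $\beta\in S_2$ have odd order, and let $\sqrt{\alpha\beta}$ be the square root of odd order. The rule gives $\epsilon_4\sqrt{\alpha\beta}\in S_1\cap S_2$. Applied again, with both characters equal to this one, it gives $\sqrt{\alpha\beta}\in S_1\cap S_2$.

So the elements of odd order of $S_1\cap S_2$ form a subset of a finite abelian group of odd order which is stable under midpoints. Such a subset, if non-empty, is a coset of a subgroup: once translated to contain the identity, it is stable under square roots, hence under squares, hence under products. Our coset contains $\sqrt{\alpha_1\beta_1}$ and $\sqrt{\alpha_2\beta_2}$, which have coprime orders. It therefore contains $1$.
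\end{proof}

\subsubsection{End of the proof}
Take $f$, $j$ and $s$ as in lemma \ref{LemChoice}. Choose $\{\psi_1,\psi_2\}=\{1,\eps^{-1}\}$ so that $\rhobar$ is the reduction of one of the two lattices $T_i=\rho_f(1-s_i)\otimes\psi_i$. Choose $F$ as in proposition \ref{PropMidpoint}.

The deformation $T_i\otimes\Lambda_n$ is a specialization of the Hecke algebra of $\bar T_i$ at level $\Sigma\cup Q_n$. Specialize $\dd_{\Sigma\cup Q_n}$ to $\Lambda_n$, with $\Gamma$ acting trivially, and patch. We obtain $\dd_i\in\Lambda$. By proposition \ref{PropZeta}, it suffices to show that $\dd_1$ and $\dd_2$ are units.

\paragraph{Primes other than $\varpi$.}
Kato's reciprocity law computes the pairing of the zeta element with $\exp$ in terms of the $L$-value without its Euler factor at $p$. In $b^\circ$, the operator $(1-\varphi)^{-1}$ restores this Euler factor. In the supersingular case, this is because
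\[
(1-\varphi)^{-1}e\equiv\varphi(e)/\det(1-\varphi)\pmod{\mathrm{Fil}^0}
\]
and $\varphi(e)\notin\mathrm{Fil}^0$. In the ordinary case, one linear factor is restored, and the other is a unit because $s_i<k-1$. Hence
\[
\dd_i\,\Xcal(b_i^\circ)\doteq\Lcal_{s_i}(\psi_i)\qquad\text{in }\Lambda[1/p].
\]
By propositions \ref{PropPatched} and \ref{PropMidpoint}, these elements are non-zero, and $\dd_1\dd_2^\iota$ is a unit of $\Lambda[1/p]$.

\paragraph{The prime $\varpi$.}
Suppose that $\varpi$ divides $\dd_i$. Let $\kappa$ be a torsion point and let $x$ be the classical point $T_i\otimes\kappa$, at a level $n$ far enough along the ultrafilter. The zeta element of $x$ then has trivial image in $H^1(\Gp,T_x/\varpi)$. So its local Iwasawa class modulo $\varpi$ lies in $(\gamma-1)\mathbf D(T_x/\varpi)^{\psi=1}$, where $\gamma$ generates $\Z_p^\times$.

The kernel and the cokernel of \eqref{EqColmez} for $T_i/\varpi$ are killed by a non-zero polynomial $Q$ in $\diag(p,1)$. As $\kappa$ is unramified at $p$, the map for $T_x/\varpi$ is obtained from it by an unramified twist. Let $\mu(x)$ be the specialization at $x$ of the element of theorem \ref{TheoCW}. Then $Q(\kappa(p)^{\pm1})^2\mu(x)$ lies, modulo $\varpi$, in the image of $\diag(\gamma,1)-1$. It therefore vanishes modulo $\varpi$ on the vectors of $\Pi_p(T_x)$ fixed by $\diag(\Z_p^\times,1)$.

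Take the normalized class of $f$, remove its Euler factors at $\Sigma^{(p)}\cup Q_n$, twist it by $\psi_i\kappa$ and evaluate it on $z^{s_i-1}$. The result is an integral class in completed cohomology. By theorem \ref{TheoCW}, it is given by such a fixed vector. The value of $(0,\infty)$ on it is $\Lcal_{s_i}(\psi_i\kappa)$ up to a unit. So $\varpi$ divides
\[
Q(\kappa(p)^{\pm1})^2\,\Lcal_{s_i}(\psi_i)(\kappa)
\]
for every torsion point $\kappa$. Both factors are values of power series which are non-zero modulo $\varpi$. This contradicts lemma \ref{LemSmall}.

Hence $\dd_1$ and $\dd_2$ are units, and theorem \ref{TheoCorps} is proved.\qed

\paragraph{Concluding remarks:}
(i) The essential use of hypothesis \ref{HypImage} is in lemma \ref{LemSocle}, which needs a non-scalar Frobenius at $q$. Without it, proposition \ref{PropInjective} would require the non-vanishing of toric periods on sums of pure tensors, which we cannot prove.

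(ii) Hypothesis \ref{HypLocal} enters through lemma \ref{LemMultOne}, theorem \ref{TheoCW} and the factor $\egot_\sigma$.

(iii) Proposition \ref{PropMidpoint} gives the vanishing of a $\mu$-invariant in tame directions. The proof neither uses nor yields the vanishing of the cyclotomic $\mu$-invariant.

\end{document}
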